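\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{opr}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\newcommand{\Proof}{\noindent{\em Proof. }}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\bt}{{\bf t}}
\newcommand{\pt}{{\rm pt}}
\newcommand{\sM}{{\sf M}}
\newcommand{\sS}{{\sf S}}

\title{K\"ahler Limits of Quantum Cohomology Rings\\ of Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be an arbitrary projective manifold of dimension $n$ with a generic ample class $\omega$. For $t>0$ we consider the factor of the small quantum cohomology ring on which the eigenvalues of $c_1$ have order greater than $t$. We prove that the product of $n$ divisor classes in this factor has a limit, which is a rational multiple of the point class. This attaches an intersection form to the class $\omega+tK_X$, also outside the K\"ahler cone. These forms obey a wall-crossing law, annihilate the divisors swept out by sufficiently negative curves, and vanish beyond the pseudo-effective threshold. The proof uses quantum $K$-theory at roots of unity of large prime order.
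\end{abstract}

\section{Introduction}

In \cite{Ba}, Batyrev attached to a toric manifold a family of rings depending on a class in $H^2$. He showed that the family degenerates to the cohomology ring when the class goes to infinity inside the K\"ahler cone, and he observed that other directions lead to other birational models. He expected properties of this kind to hold for general K\"ahler manifolds.

Inside the K\"ahler cone the limit is now built into the definition of quantum cohomology. Outside the cone one must take into account that the rank of cohomology changes. For toric varieties, Gonz\'alez and Woodward \cite{GW} showed that each step of the minimal model program splits off a factor of the ring, and that the time of the step can be read from the eigenvalues on that factor; see also \cite{Ir1}. Decompositions are also known for blow-ups \cite{Ir2} and for certain variations of GIT quotients \cite{GYY}. These results use an explicit description of the birational map. The minimal model program of a general manifold passes through singular varieties with no known quantum cohomology, and it is not clear that any limit exists.

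The aim of this paper is to construct the limit of the intersection form on divisors for every projective manifold. We make no assumption on the first Chern class, on semisimplicity, or on convergence.

Let $X$ be a connected complex projective manifold of dimension $n$, let $K=-c_1$ be its canonical class, and let $\omega$ be a generic ample real class. Give the Novikov monomial $Q^\beta$ the order $\omega\cdot\beta$. A series {\em has a limit} if it contains no monomial of negative order, and the limit is then its constant term. The orders of the non-zero eigenvalues of quantum multiplication by $c_1$ will be called {\em walls}. If $t>0$ is not a wall, let $e_t$ be the idempotent of the small quantum cohomology ring belonging to the eigenvalues of order $>t$, including the eigenvalue $0$. Put
\[ t_0=\sup\{t:\ \omega+tK \mbox{ is pseudo-effective}\}\in(0,\infty]. \]

The idempotent $e_t$ itself usually has no limit. For an odd-dimensional quadric the ring is defined by $h^{n+1}=4Qh$, and beyond the wall one has $e_t=1-h^n/4Q$. Nevertheless we prove the following.
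\bigskip

{\bf I}: For all $D_1,\dots,D_n\in H^2(X,\QQ)$ the product $e_t*D_1*\cdots*D_n$ has a limit. This limit is $F_t(D_1,\dots,D_n)\cdot\pt$ with $F_t(D_1,\dots,D_n)\in\QQ$ (Theorem \ref{limit}). Before the first wall, $F_t$ is the intersection form of $X$.
\medskip

{\bf II}: A wall $t_1$ determines a rational curve class $\beta$ with $c_1\cdot\beta=1$ and $(\omega+t_1K)\cdot\beta=0$. If $t_1<t_0$, the jump of the polynomial $F_t(D,\dots,D)$ at $t_1$ is divisible by $D\cdot\beta$ (Theorem \ref{wall}).
\medskip

{\bf III}: $F_t=0$ for $t>t_0$ (Theorem \ref{vanish}). Thus the intersection form of a uniruled manifold is carried entirely by the non-zero eigenvalues of $c_1$. In particular, there are at least $b_2(X)$ of them, counted with multiplicity (Corollary \ref{count}).
\medskip

{\bf IV}: The one-point descendant invariants of a class $\beta$ define a divisor class $\Theta_\beta$. It lies in the kernel of $F_t$ as soon as $(\omega+tK)\cdot\beta$ is sufficiently negative (Theorem \ref{orth}).
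\bigskip

These are the properties one expects of the intersection form of the model reached at time $t$ by the minimal model program with scaling of $\omega$. We do not prove that $F_t$ always equals this form. In Theorem \ref{minimal} we show that the last form computes the volume $K_Y^n$ of a singular minimal model $Y$, under a non-vanishing hypothesis on the exceptional divisors, and we verify the hypothesis for contractions of smooth divisors. Removing it would be a step towards the symplectic invariance of Kodaira dimension (\cite{Wu}, Question 1.1), which we leave open.

The proof of I is arithmetic. We represent an approximation of the quantum ring by integral operators, in such a way that $Q^\beta$ acts as $Q^{p\beta}$ and a class of complex degree $j$ acts, to leading order, as $p^j$ times its cup product. Line bundles act as $p$-th powers of difference operators. This forces a product of $k$ divisors on the factor $e_t$ to be about as small as $p^k$. Comparing this with the leading term, where $j\le n$, gives the theorem.

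The representation is an analogue of the quantum Steenrod operations of Fukaya and Seidel--Wilkins \cite{SW}. Their relation to $p$-curvature was found by Lee \cite{Lee} and applied to monotone manifolds in \cite{Ch,PS}. Versions in quasimap $K$-theory appear in \cite{KS,BL}. For general $X$ the Gromov--Witten invariants are only rational numbers, so we derive the operators from Givental's permutation-equivariant theory \cite{GiX}.

Sections 2 and 3 contain the facts on the quantum spectrum and on rational curves that we need. The operators are constructed in Section 4 and estimated in Section 5. Property I is proved in Section 6, property II in Section 7, and properties III and IV in Section 8. Section 9 treats minimal models.

\section{The spectrum of the quantum cohomology ring}

We write $H^k=H^{2k}(X,\QQ)$, $H=\bigoplus H^k$ and $N=\dim H$, and we fix a homogeneous basis $\{\phi_\alpha\}$ with dual basis $\{\phi^\alpha\}$. Curve classes are taken in the lattice $N_1(X)$ of numerical classes. The class $\omega$ is {\em generic} if it is injective on $N_1(X)$.

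For a ring $A$, let $A((Q))$ be the ring of series $\sum a_\beta Q^\beta$ having finitely many terms below each order. Let $A[[Q]]$ be the subring of series supported on effective classes. We put $|a|=\exp(-\mbox{order of }a)$, and use the maximum norm for vectors and matrices. For $D\in H^1$, let $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$.

The small quantum cohomology ring is $QH=(H\otimes\QQ((Q)),*)$. A {\em point} is an algebra homomorphism $\chi$ from $QH$ to the algebraically closed field of Hahn series over $\overline\QQ$ with exponents in $N_1(X)\otimes\QQ$. Let $t_\chi$ be the order of $\chi(c_1)$. It lies in $(0,\infty]$, because $c_1$ is nilpotent at $Q=0$.

\begin{opr}
{\rm The finite values of $t_\chi$ are the {\em walls}. If $t>0$ is not a wall, $e_t\in QH$ is the idempotent with $\chi(e_t)=1$ exactly when $t_\chi>t$.}
\end{opr}

Since $\QQ((Q))$ is complete, conjugate points have the same $t_\chi$. So $e_t$ is indeed defined over $\QQ((Q))$.

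\begin{prop}\label{slope}
If $t_\chi=\infty$, then $\chi$ vanishes on $H^1$. Otherwise let $\beta\in N_1(X)\otimes\QQ$ be the unique class with $\omega\cdot\beta=t_\chi$. Then $c_1\cdot\beta=1$. Moreover $|\chi(D)|\le e^{-t_\chi}$ for all $D\in H^1$, with equality if and only if $D\cdot\beta\ne0$.
\end{prop}

\Proof Let $U=c_1*$ and $C=D*$, and let $\mu$ act on $H^k$ by $k$. The divisor and dimension axioms give
\[ \partial_DU=\partial_{c_1}C=C+[C,\mu]. \]
Let $\Pi$ be the projector onto the local factor at $\chi$. It commutes with $U$ and $C$, and ${\rm tr}(U\partial_D\Pi)=0$ because $\partial_D\Pi$ is off-diagonal. Multiplying the identity by $\Pi$ and taking traces, we get $\partial_D\chi(c_1)=\chi(D)$. Now compare leading terms, first for $D=c_1$ and then for general $D$. \qed

We also use the fundamental solution of the big quantum product $*_\tau$:
\[ M_\tau(z)\phi=\phi+\sum_{\beta,m,\alpha}\frac{Q^\beta}{m!}
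\Big\langle\phi,\tau,\dots,\tau,\frac{\phi_\alpha}{z-\psi}\Big\rangle_{0,m+2,\beta}\phi^\alpha . \]
It equals $e^{\tau/z}$ at $Q=0$, and
\[ z\,\partial_\phi M_\tau=M_\tau\circ(\phi\,*_\tau),\qquad (D+z\partial_D)M_\tau=M_\tau\circ(D\,*_\tau). \]
If $\tau\in H^{\ge2}$, the coefficient of $Q^\beta$ is a polynomial in $\tau$ and $z^{-1}$. By the dimension axiom, each of its matrix entries has the form
\begin{equation}\label{homog}
m\,z^{-j}+(\mbox{terms involving $\tau$, with higher powers of }z),\qquad m\in\QQ .
\end{equation}
For $\beta\neq0$ we define $G_\beta\in\QQ$ and $\Theta_\beta\in H^1$ by
\[ M_0(z)1=1+\sum_{\beta\ne0}Q^\beta\big(G_\beta\,z^{-c_1\cdot\beta}+\Theta_\beta\,z^{-c_1\cdot\beta-1}\big)\pmod{H^{\ge2}} . \]
Thus $G_\beta=\langle\psi^{c_1\cdot\beta-2}\,\pt\rangle_{0,1,\beta}$ and $\Theta_\beta={\rm ev}_*\big(\psi^{c_1\cdot\beta-1}\cap[\overline M_{0,1}(X,\beta)]^{\rm vir}\big)$.

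\section{Rational curves through a general point}

A class is {\em free} if it is represented by a non-constant map $u:\PP^1\to X$ with $u^*T_X$ globally generated. A free class has $c_1$-degree at least $2$. We write $\gamma\le\beta$ if $\beta-\gamma$ is effective. The next lemma combines the minimality argument of Koll\'ar and Ruan \cite{Ko2,Ru} with Givental's graph spaces \cite{Gi}.

\begin{lemma}\label{free}
Let $\beta\ne0$.

{\rm (i)} Let $\tau\in H^{\ge2}$. If the $H^0$-component of the coefficient of $Q^\beta$ in $M_\tau1$ has a pole of order $j>0$, then there is a free class $\gamma\le\beta$ with $c_1\cdot\gamma\ge j$.

{\rm (ii)} Suppose that $c_1\cdot\gamma<c_1\cdot\beta$ for all free classes $\gamma<\beta$. Then $G_\beta\ge0$, and $G_\beta>0$ if $\beta$ is free.
\end{lemma}

\Proof Let $x\in X$ be very general, so that every rational curve through $x$ is free (\cite{Ko}, II.3.11). Consider stable maps to $X\times\PP^1$ of class $(\beta,1)$ which have no non-constant bubble over $\infty$ and take the value $x$ there. Insert $\tau$ at their marked points. After embedding $X$ in a projective space, Givental's morphism maps this moduli space properly to an affine space of polynomial maps. The morphism is equivariant for rotations of $\PP^1$, and the weights on the affine space are positive multiples of $z$.

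By virtual localization, the coefficient in (i) is the equivariant integral of the virtual class. A non-zero term $z^{-j}$ comes from a class of dimension $j$. So it can occur only if the image in the affine space has dimension at least $j$.

A point of the image is determined by the parametrized component $u$, of class $\beta'$, and by the positions of the non-constant bubbles, of classes $\gamma_i$. The maps $u$ form a manifold of dimension $c_1\cdot\beta'$. Let $Z_i$ be the closed set swept out by the stable maps of class $\gamma_i$. If $x\notin Z_i$, then for given $u$ the $i$-th bubble has finitely many possible positions. Hence this stratum of the image has dimension at most $c_1\cdot\beta'+s$, where $s=\#\{i:x\in Z_i\}$.

For each of these $s$ indices there is a free curve through $x$ of class $\le\gamma_i$. Smoothing the union of these curves and $u$ (\cite{Ko}, II.7.6), we obtain a free class $\gamma\le\beta$ with $c_1\cdot\gamma\ge c_1\cdot\beta'+2s$. This proves (i).

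In (ii), a stratum of dimension $\ge c_1\cdot\beta$ must have $\gamma=\beta$, hence $s=0$ and $\beta'=\beta$. The virtual class therefore pushes forward to the closure of the unobstructed space of based maps of class $\beta$. If this space is not empty, its equivariant multiplicity is positive. \qed

\begin{coro}\label{threshold}
{\rm (i)} In Lemma \ref{free}{\rm (i)} one has $t_0\,j\le\omega\cdot\beta$.

{\rm (ii)} If $t>t_0$, then $(\omega+tK)\cdot\beta$ is unbounded below on the classes with $G_\beta\ne0$.
\end{coro}

\Proof Part (i) holds because a pseudo-effective class is non-negative on free classes.

For (ii), choose a general ample $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt, $\Delta-\omega/t$ is ample, and $K+\Delta$ is not pseudo-effective. By \cite{BCHM}, Corollary 1.3.3, there is a birational contraction from $X$ to a $(K+\Delta)$-Mori fibre space $X'$. Its general fibre is a klt Fano variety. By Xu's theorem (\cite{Xu}, Theorem 1.1), every klt Fano variety contains a free rational curve in its smooth locus. A general deformation of this curve in $X'$ avoids any given subset of codimension two. It therefore lifts to a free curve $C$ on $X$ with $(\omega+tK)\cdot C<0$.

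For $m\ge1$, let $\beta$ have the least $\omega$-degree among the free classes with $c_1\cdot\beta\ge m\,c_1\cdot C$. Then $G_\beta>0$ by Lemma \ref{free}(ii), and $(\omega+tK)\cdot\beta\le m(\omega+tK)\cdot C$. \qed

\section{An integral model at a root of unity}

Congruence {\em up to order} $R$ means congruence modulo monomials of order $>R$. For a ring $\OO$, we denote by $H\otimes\OO$ the free module on the basis $\{\phi_\alpha\}$.

\begin{theo}\label{model}
Let $R>0$. For every sufficiently large prime $p$ there is a valuation ring $\OO$ of characteristic $0$ and residue characteristic $p$, containing a primitive $p$-th root of unity $\zeta$, with real valuation $v$ normalized by $v(1-\zeta)=1$, such that $V=H\otimes\OO[[Q]]$ carries:
\begin{itemize}
\item a commutative $\OO[[Q]]$-algebra structure $\bullet$, congruent to $*$ up to order $R$;
\item an $\OO$-algebra homomorphism $\Phi:(V,\bullet)\to{\rm End}_{\OO[[Q]]}V$ with $\Phi(Q^\beta y)=Q^{p\beta}\Phi(y)$;
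\item for each integral $D\in H^1$, an $\OO$-linear operator $\sigma_D$ with $\sigma_DQ^\beta=\zeta^{D\cdot\beta}Q^\beta\sigma_D$.
\end{itemize}
These have the following properties.

{\rm (a)} Each $\sigma_D$ commutes with the image of $\Phi$.

{\rm (b)} $\sigma_D^p=\Phi(L_D)$, where $L_D\in V$ is congruent to $\exp(-D*)1$ up to order $R$.

{\rm (c)} There are $\tau\in H^{\ge2}\otimes\OO$, $z_0\in\OO$ with $v(z_0)=1$, and $g\in GL(V)$, such that $S=M_\tau(z_0)\,g$ satisfies, up to order $R$,
\[ \sigma_D\equiv S^{-1}\circ e^{-D}\zeta^{\partial_D}\circ S,\qquad
\Phi(\phi)\equiv p^k\,S^{-1}\circ(\phi\,\cup)\circ S\quad(\phi\in H^k). \]
\end{theo}

We first recall the results on quantum $K$-theory used in the proof. Identify topological $K^0(X)\otimes\QQ$ with $H$ by the Chern character, so that the Adams operation $\Psi^m$ acts on $H^k$ by $m^k$. Let $\Lambda$ be a power series ring over $\QQ[[Q]]$ in finitely many variables, with maximal ideal $\Lambda_+$. Let $\Psi^m$ raise each monomial of $\Lambda$ to the $m$-th power. Conditions on functions of $q$ are imposed on the coefficient of each monomial. We write ${\cal K}_-$ for the rational functions of $q$ that vanish at $\infty$ and have poles only at roots of unity.

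To a sequence $\bt_1,\bt_2,\ldots\in H\otimes\Lambda_+$, Givental \cite{GiX} attaches the function
\[ f(\bt_1,\bt_2,\dots)=1-q+\bt_1+\sum_{\beta,{\bf l},\alpha}\frac{Q^\beta\phi_\alpha}{\prod_r l_r!}
\Big\langle\frac{\phi^\vee_\alpha}{1-qL},\bt_1,\dots;\bt_2,\dots\Big\rangle_{\beta,{\bf l}} . \]
Here $\{\phi_\alpha^\vee\}$ is the dual basis for the Euler pairing. The correlator is $\prod_r r^{-l_r}$ times the supertrace of a permutation of the marked points having $l_r$ cycles of length $r$, apart from the first point, which is fixed. The permutation acts on the cohomology of the virtual structure sheaf tensored with the insertions. Each $r$-cycle carries $\bt_r$, and the dependence on it is $\Psi^r$-linear. The sum lies in ${\cal K}_-$.

\begin{theo}[Givental, Givental--Tonita]\label{adelic}
Put $z=-\log q$.

{\rm (i)} At $Q=0$ one has $f=(1-q)\exp\sum_k\Psi^k(\bt_k)/k(1-q^k)$.

{\rm (ii)} The expansion of $f$ at $q=1$ lies on the image of the cohomological Givental cone under a multiplication operator $\Delta$. This operator is $e^{-\tau^0/z}$ times a unit of $H[[z]]$, where $\tau^0\in H^{\ge2}$. The tangent space at $f$ is $T_1=\Delta M_\tau\,H[[z]]\hat\otimes\Lambda$ for some $\tau\equiv\tau^0$ modulo $\Lambda_+$, and $f\in zT_1$.

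{\rm (iii)} Let $\eta$ be a root of unity of order $m>1$. The expansion of $f$ at $q=\eta$ in the variable $u=q^m$ lies in
\[ T_\eta=\Delta_\eta\,\Psi^m\big(T_1(\bt_m,\bt_{2m},\dots)\big)\otimes_{\Psi^m\Lambda}\Lambda . \]
Here $\Psi^m$ sends $q$ to $u^m$, and $\Delta_\eta$ is a unit of $H\otimes\CC[[u-1]]$.

{\rm (iv)} The operators $\sigma_D=e^{-D}q^{\partial_D}$ preserve all the spaces $T_\eta$.
\end{theo}

See \cite{GiX}, Theorems 1 and 2 and Section 3, and \cite{GT} for $\Delta$. The class $\tau^0$ comes from the Todd class. It is the reason for the auxiliary variables in Step 3 below.
\bigskip

\noindent{\em Proof of Theorem \ref{model}.} We take all $\bt_r$ equal to one element $\bt$. Call a series {\em integral} if its numerical coefficients lie in $\ZZ[1/N_0]$ or $\ZZ[1/N_0][\zeta]$, where denominators $1-q^m$ are allowed. The integer $N_0$ is sufficiently divisible and independent of $p$. We assume that $\bt$ is integral.
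\medskip

{\em Step 1. A common basis.} Let $\sM\phi$ be the derivative of $f$ with respect to $\bt_1$ in the direction $\phi\in H$. Then $\sM\in1+{\cal K}_-$, and $\sM\equiv1$ modulo $\Lambda_+$. For $\eta\ne1$ the space $T_\eta$ does not depend on $\bt_1$. So the columns of $\sM$ lie in every $T_\eta$. They form a basis of it over the power series ring, because they do so modulo $\Lambda_+$. Also $f=(1-q)\sM1$, because $f/(1-q)$ lies in every $T_\eta$ and in $1+{\cal K}_-$.

When the inputs are equal, summing over cycle types takes invariants of symmetric groups. Hence $\sM$ and its $\bt_1$-derivatives are integral. We obtain the following principle:
\begin{quote}
$(*)$ If an integral matrix $B$ has its columns in every $T_\eta$, then the entries of $\sM^{-1}B$ are integral Laurent polynomials in $q$.
\end{quote}
It applies to $B=\sigma_D\sM$ and to $B=(1-q)\partial_\phi\sM$.

The quotient $T_1/zT_1$ is a free module of rank one over ${\cal R}=(H\otimes\Lambda,*_\tau)$, generated by $\sM1$. Let $\hat\phi$ be the derivative of $\tau$ with respect to $\bt_1$ in the direction $\phi$. Differentiating $f=(1-q)\sM1$ shows that $\sM\phi=\hat\phi\cdot\sM1$ in this quotient. The operator $(1-q)\partial_\phi$ acts on it by $\hat\phi$, and $\sigma_D$ acts by
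\[ L_D=\exp\big(-(D+\partial_D\tau)*_\tau\big)1 . \]
By $(*)$, the structure constants of ${\cal R}$ and the elements $L_D$ are integral in the basis $\{\hat\phi_\alpha\}$.
\medskip

{\em Step 2. The homomorphism $\Phi$.} By Theorem \ref{adelic}(iii), the quotient $T_\zeta/(u-1)T_\zeta$ is the base change of $T_1/zT_1$ by $\Psi^p$. So ${\cal R}$ acts on it $\Psi^p$-linearly. Let $\Phi$ be this action, written in the basis $\sM$. For $w\in T_1$ one has
\[ \sigma_D\,\Psi^p(w)=\Psi^p\big(e^{-(D+z\partial_D)/p}\,w\big), \]
since $\zeta^{\partial_D}$ fixes the monomials $Q^{p\beta}$. Hence, at $q=\zeta$, the operator $\sigma_D$ commutes with $\Phi({\cal R})$, and $\sigma_D^p=\Phi(L_D)$.

To see that $\Phi(\hat\phi)$ is integral, adjoin a variable $\epsilon$ and replace the single input $\bt_p$ by $\bt+\epsilon\phi$. Then $\sM$ becomes $\sM+\epsilon^p\sM'+\cdots$. The matrix $p\,\sM'$ is integral, because it is the trace of one $p$-cycle on the invariants of the permutations of the other points.

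Only the spaces $T_\eta$ with $\eta^p=1$ change, and their variations have at most simple poles. The variation of $T_\zeta$ is given by the operator $\Psi^p(z^{-1}\hat\phi\,*_\tau)$, and $\Psi^p(z)=-p\log u$. So $(*)$ applies to $B=p(1-q^p)\sM'$, and the value of $\sM^{-1}B$ at $q=\zeta$ is $\Phi(\hat\phi)$.
\medskip

{\em Step 3. The choice of $\bt$.} Write $\tau^0=\sum_{d\ge2}\tau^0_d$ with $\tau^0_d\in H^d$. Let the variables of $\Lambda$ be $x_d,y_d$ for $2\le d\le n$. Let $A$ be the ring generated over $\ZZ[1/N_0]$ by these variables and by the inverses of all $1-x_d^m$ and $1-y_d^m$. We take
\[ \bt=\sum_d(y_d-x_d)\tau^0_d+\sum_{0<\omega\cdot\beta\le R}\bt_\beta Q^\beta,\qquad \bt_\beta\in H\otimes A . \]
At $Q=0$ the matrix $\sM$ is multiplication by $\Gamma=\exp\sum_k\Psi^k(\bt|_{Q=0})/k(1-q^k)$. Therefore
\begin{equation}\label{tauzero}
\tau|_{Q=0}=\sum_d\big(1-l_d(x_d)+l_d(y_d)\big)\tau^0_d,\qquad l_d(x)=\sum_{k\ge1}k^{d-2}x^k .
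\end{equation}
Since $d\ge2$, the functions $l_d$ are rational. For the same reason, all Laurent coefficients of $\Gamma^{\pm1}$ at roots of unity lie in $H\otimes A\otimes\CC$.

Put $\sS=\Gamma^{-1}\sM=1+\sum_{\beta\neq0}\sS_\beta Q^\beta$, so that $\sS_\beta\in{\cal K}_-$. We claim that $\tau_\beta$ and $\sS_\beta$ have coefficients in $A\otimes\CC$, and that $\sS_\beta$ has finitely many poles, each of finite order. We argue by induction on $\omega\cdot\beta$.

The columns of $\sS$ lie in $\Gamma^{-1}T_\eta$. This determines the polar part of $\sS_\beta$ at $\eta$. If $\eta$ has order $m>1$, that polar part depends only on lower terms. It vanishes for large $m$, since $\Gamma^{-1}T_\eta$ has a basis of the form $1+\sum_{\gamma\neq0}B_\gamma Q^{m\gamma}$. At $\eta=1$ it is $\tau_\beta/(1-q)$ plus an expression in lower terms. Finally, $f=(1-q)\sM1$ gives $\bt_\beta=\lim_{q\to\infty}(1-q)\sS_\beta1$. So $\bt_\beta-\tau_\beta$ is determined by lower terms and has coefficients in $A\otimes\CC$. The claim follows.

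The same relation lets us choose the finitely many $\bt_\beta$ successively, enlarging $N_0$, so that
\begin{equation}\label{cancel}
\tau_\beta=0\quad\mbox{for }0<\omega\cdot\beta\le R .
\end{equation}

All the matrices of Steps 1 and 2 are obtained from $\sS$, $\tau$ and the bases of the spaces $\Gamma^{-1}T_\eta$. So they have coefficients in $A\otimes\CC$. Those that are integral as power series therefore have coefficients in $A$ or $A[\zeta]$. At $Q=0$ we have $\hat\phi=\phi$. Enlarging $N_0$ again, we replace $\{\hat\phi_\alpha\}$ by an $A[[Q]]$-equivalent basis of ${\cal R}$ which is congruent to $\{\phi_\alpha\}$ up to order $R$.
\medskip

{\em Step 4. Specialization.} Let $\OO$ be the valuation ring of an algebraically closed extension of $\QQ_p$ with a real valuation and with residue field transcendental over ${\bf F}_p$. Choose $y_d\in\OO$ with transcendental residue, and choose $x_d$ with $l_d(x_d^p)=1+l_d(y_d^p)$. Then $x_d$ is also a unit with transcendental residue. So we obtain a homomorphism $\iota:A\to\OO$.

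Specialize the matrices of $\sigma_D$ and $\Phi$ by $\iota$. Specialize the structure constants of ${\cal R}$ and the elements $L_D$ by $\iota\circ\Psi^p$. Then $\Phi$ becomes $\OO$-linear. By (\ref{tauzero}) and (\ref{cancel}), $\iota\circ\Psi^p$ sends $\tau$ to $0$ up to order $R$. This gives the product $\bullet$ and properties (a) and (b).

For (c) we work up to order $R$. For large $p$ the matrix $\sS$ is regular at $\zeta$, and $\Gamma^{-1}T_\zeta$ is the standard lattice, on which $\phi\in H^k$ acts by $p^k\phi\,\cup$. So the formulas of (c) hold with $\sS(\zeta)$ in place of $S$.

At $q=1$ we have $\sS=e^{-\tau/z}h(z)M_\tau(z)\,g(z)$, where $h$ is a multiplication operator and $h,g$ are invertible power series. The pole orders here are bounded independently of $p$. So this factorization persists, with another $g$, if we replace $h$ and $z=-\log q$ by Taylor polynomials of sufficiently high fixed degree. The new $g$ and its inverse are then rational functions of $q$, regular at $q=1$ and independent of $p$. For large $p$ we may evaluate them at $\zeta$ over $\OO$. The factor $e^{-\tau/z}h$ commutes with cup products and does not involve $Q$, so it cancels from the formulas. This proves (c). \qed

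\section{Estimates for difference operators}

From now on, a statement about the model of Theorem \ref{model} is meant for all sufficiently large $R$ and, given $R$, for all sufficiently large $p$. {\em Constants never depend on $R$ or $p$.} We extend $\bullet$, $\Phi$ and $\sigma_D$ to $H\otimes\OO((Q))$.

For $0<\rho<1$ define the Gauss norm
\[ \Big|\sum a_\beta Q^\beta\Big|_\rho=\max_\beta\rho^{\,v(a_\beta)}e^{-\omega\cdot\beta}. \]
It is multiplicative, so it extends to the fraction field ${\bf F}$ of $\OO((Q))$. We have
\[ |p|_\rho=\rho^{p-1},\qquad |\zeta^{\partial_D}a-a|_\rho\le\rho\,|a|_\rho,\qquad |\Phi(a)|_\rho\le|a|^p\quad(a\in\OO((Q))). \]
Put $\delta_D=\sigma_D-1$. This operator has norm at most $1$ on $H\otimes{\bf F}$, and $Z=\sigma_D^p-1$ is ${\bf F}$-linear. The following lemma adapts the twisted polynomial method of Christol and Dwork; see \cite{Ke}, Chapter 6.

\begin{lemma}\label{skew}
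Let $w\in H\otimes{\bf F}$ satisfy $G(Z)w=0$, where $G=\sum_{i=0}^m G_iT^i$ has $\sigma_D$-invariant coefficients. Let $\rho\le r\le1$.

{\rm (i)} If $G_m=1$ and $|G_i|_\rho\le r^{p(m-i)}$ for all $i$, then $|\delta_D^kw|_\rho\le r^{k-N}|w|_\rho$ for all $k$, and $|Zw|_\rho\le r^{p-N}|w|_\rho$.

{\rm (ii)} If $r>\rho$, $G_0\ne0$ and $|G_i|_\rho\,r^{pi}\le|G_0|_\rho$ for all $i$, then $|\delta_D^kw|_\rho\ge r^{k+N}|w|_\rho$ for all $k$.
\end{lemma}

\Proof We omit the indices $D$ and $\rho$. In the skew polynomial ring ${\bf F}[\delta]$ one has $\delta a=\sigma(a)\delta+(\sigma(a)-a)$. Hence the norm $\|\sum a_i\delta^i\|_s=\max|a_i|s^i$ is multiplicative for $s>\rho$, and by continuity for $s=\rho$. The element $Z=(1+\delta)^p-1$ is central, and $\|Z\|_s=s^p$ for $\rho\le s\le1$. Let $P=\sum P_i\delta^i$ be the monic generator of the annihilator of $w$, and let $d\le N$ be its degree. Write $G(Z)=P'P$.

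(i) We have $\|G(Z)\|_r=r^{pm}$. Both factors are monic, so $\|P\|_r=r^d$. Then $\delta^jP$ is monic of degree $j+d$ and has norm $r^{j+d}$. By induction on $k$,
\[ r^{-k}|\delta^kw|\le\max_{i<d}r^{-i}|\delta^iw|\le r^{-N}|w|. \]
The bound for $Zw$ follows from $\|Z\|_r=r^p$.

(ii) The norm $\|G(Z)\|_s=|G_0|$ is constant for $\rho\le s<r$. The norms of both factors are non-decreasing in $s$, so $\|P\|_s$ is constant as well. Hence $|P_i|r^i\le|P_0|$ for all $i$, and therefore $|\delta^iw|\ge r^i|w|$ for some $1\le i\le N$. Repeat the argument with $\delta^iw$ in place of $w$. We obtain $k'$ with $k\le k'\le k+N$ and $|\delta^{k'}w|\ge r^{k'}|w|$. Finally, $|\delta^kw|\ge|\delta^{k'}w|$. \qed

A truncation of $e_s$ lies in $H\otimes\OO((Q))$ for large $p$, and it is almost idempotent for $\bullet$. The iteration $e\mapsto3e^2-2e^3$ converts it into a $\bullet$-idempotent $e'_s$ with $|e'_s-e_s|\to0$ as $R\to\infty$. Fix an integral class $D_0$ which is non-zero on the classes $\beta$ of all walls.

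\begin{prop}\label{bounds}
Let $0<s\le t$, where $s$ is not a wall, and put $\rho=e^{-t}$. There is a constant $C$ with the following properties.

{\rm (i)} $|\Phi(e'_s)|_\rho\le C$.

{\rm (ii)} $|\delta_{D_0}w|_\rho\ge C^{-1}|w|_\rho$ on the kernel of $\Phi(e'_s)$.

{\rm (iii)} Let $D$ be integral, with $|\chi(D)|\le\rho$ whenever $t_\chi>s$. On the image of $\Phi(e'_s)$, the operator $\delta_D^k$ has norm at most $\rho^{k-N}$ for every $k$, and $\Phi(1-L_D)$ has norm at most $\rho^{p-N}$.
\end{prop}

\Proof Put $\hat D=1-\exp(-D*)1\in QH$, so that $|\chi(\hat D)|=|\chi(D)|$. Recall that $\Phi(1-L_D)=-Z$.

Suppose that $|\chi(D)|\le r$ whenever $t_\chi>s$, where $r\ge\rho$. Then all roots of the characteristic polynomial of $e_s*\hat D$ have norm at most $r$. The characteristic polynomial of $e'_s\bullet(1-L_D)$ converges to it as $R\to\infty$, so its coefficients satisfy the same bounds. Applying $\Phi$, we obtain the hypothesis of Lemma \ref{skew}(i) on the image of $\Phi(e'_s)$. With $r=\rho$ this proves (iii).

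By Proposition \ref{slope}, the same argument applies to $D_0$ with $r=e^{-s}$. Moreover, there is $r_+\in(r,1]$ such that all eigenvalues of $e_s+(1-e_s)*\hat D_0$ have norm at least $r_+$. The constant term of the characteristic polynomial of $e'_s+(1-e'_s)\bullet(1-L_{D_0})$ has the same leading coefficient as that of this element. This coefficient is a non-zero rational number, hence a unit in $\OO$. So Lemma \ref{skew}(ii) applies, with $r_+$, on the kernel of $\Phi(e'_s)$. This gives (ii).

For (i), choose $k$ with $r^{k-N}<r_+^{k+N}$. Write $w=w_0+w_1$ with $w_0$ in the image and $w_1$ in the kernel. If $|w_0|_\rho>|w|_\rho$, then $|w_1|_\rho=|w_0|_\rho$, and so $|\delta_{D_0}^kw_0|_\rho<|\delta_{D_0}^kw_1|_\rho$. Therefore
\[ |w|_\rho\ge|\delta_{D_0}^kw|_\rho=|\delta_{D_0}^kw_1|_\rho\ge r_+^{k+N}|w_0|_\rho . \]
\qed

\section{K\"ahler limits}

Fix $t>0$ which is not a wall, and put $\rho=e^{-t}$.

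\begin{opr}
{\rm An element $y\in QH$ has {\em weight} $k$ if there are a constant $C$ and elements $y'\in H\otimes\OO((Q))$ such that $|y'-y|\to0$ as $R\to\infty$ and
\[ |\Phi(y')|_\rho\le C\rho^{kp}. \]
It has {\em weight $k$ in} $e_t$ if moreover $y'$ can be chosen with $e'_t\bullet y'=y'$.}
\end{opr}

By Propositions \ref{slope} and \ref{bounds}, for integral $D_i$ the product $e_t*\hat D_1*\cdots*\hat D_k$ has weight $k$ in $e_t$.

\begin{lemma}\label{lead}
Let $y\ne0$ have weight $k$. Let $Q^\beta y_0$ be its leading term, and let $j$ be the lowest degree occurring in $y_0\in H$. Then $|y|\le\rho^{k-j}$.
\end{lemma}

\Proof The element $y'$ has the same leading term as $y$. By Theorem \ref{model}(c), the coefficient of $Q^{p\beta}$ in $\Phi(y')$ is conjugate over $\OO$ to the cup product with $\Psi^p(y_0)$. Hence
\[ |y|^p\rho^{(p-1)j}\le|\Phi(y')|_\rho\le C\rho^{kp}. \]
Take $p$-th roots and let $p\to\infty$. \qed

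\begin{theo}\label{limit}
For all $D_1,\dots,D_n\in H^1$ the product $e_t*D_1*\cdots*D_n$ has a limit, equal to $F_t(D_1,\dots,D_n)\cdot\pt$ for a symmetric multilinear form $F_t$ with values in $\QQ$. For $t$ smaller than all walls, $F_t$ is the intersection form of $X$.
\end{theo}

\Proof We may assume that the $D_i$ are integral. Since $j\le n$ in Lemma \ref{lead}, we have
\begin{equation}\label{size}
|e_t*\hat D_1*\cdots*\hat D_k|\le\rho^{k-n}\quad\mbox{for all }k .
\end{equation}
For $k=n$ the product therefore has a limit. If the limit is not zero, then $j=n$, so it is a multiple of $\pt$.

Now $D=\hat D+\hat D^2/2+\cdots$ in $QH$. By (\ref{size}), the products with more than $n$ factors have norm at most $\rho<1$. So $e_t*D_1*\cdots*D_n$ has the same limit. Before the first wall, $e_t=1$. \qed

The next proposition shows that a class which occurs as a limit has slowly growing descendant invariants.

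\begin{prop}\label{growth}
Let $y$ have weight $k$ in $e_t$, and suppose that it has a limit $y_0\in H^k$. There is a constant $C'$ such that, for every $\beta$, the coefficient of $Q^\beta$ in $y_0\cup M_0(z)1$ has pole order at most $C'+\omega\cdot\beta/t$.
\end{prop}

\Proof Put $Y=p^{-k}\Phi(y')$. Then $|Y|_\rho\le C$ for a constant $C$. The difference $y'-y_0$ has order bounded below by a positive constant, so $\Phi(y'-y_0)$ has order $>R$ for large $p$. Hence $Y\equiv S^{-1}(y_0\,\cup)S$ up to order $R$. For $w=Yg^{-1}1$ we obtain
\[ w\equiv S^{-1}\sum_\gamma m_\gamma Q^\gamma,\qquad\mbox{where }\ \sum_\gamma m_\gamma Q^\gamma=y_0\cup M_\tau(z_0)1 . \]

Fix $\beta$. Choose an integral $D$ with $D\cdot\gamma\ne D\cdot\beta$ for all effective $\gamma$ with $\omega\cdot\gamma<\omega\cdot\beta$. Then take $R$ and $p$ large. Form the product over these $\gamma$,
\[ P=\prod_\gamma\Big(\frac{\sigma_D-\zeta^{D\cdot\gamma}}{1-\zeta}\Big)^{n+1}. \]
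It is a polynomial in $\delta_D/(1-\zeta)$ with coefficients in $\OO$. Since $w$ lies in the image of $\Phi(e'_t)$, Proposition \ref{bounds}(iii) gives $|Pw|_\rho\le C\rho^{-N}$. This bound does not depend on $\beta$.

After conjugation by $S$, the operator $P$ kills the terms $m_\gamma Q^\gamma$ of order less than $\omega\cdot\beta$. It multiplies $m_\beta$ by a unit of $\OO$ plus a polynomial without constant term in $(e^{-D}-1)/(1-\zeta)$. The inverse of this multiplier has norm at most $\rho^{-n}$, and so has the constant term of $S$. Looking at the coefficient of $Q^\beta$ in $Pw$, we find
\[ |m_\beta Q^\beta|_\rho\le C\rho^{-N-2n}. \]

Suppose that a component of the coefficient of $Q^\beta$ in $y_0\cup M_0(z)1$ is $mz^{-j}$ with $m\ne0$. By (\ref{homog}), the same component of $m_\beta$ has valuation exactly $-j$ for large $p$. Therefore $e^{tj-\omega\cdot\beta}\le C\rho^{-N-2n}$. \qed

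\section{Wall-crossing}

We write $F_t(D^n)$ for $F_t(D,\dots,D)$.

\begin{theo}\label{wall}
Let $t_1<t_0$ be a wall with class $\beta$. Let $s<t_1<t$, with no other wall in $[s,t]$. Then $F_s(D^n)=F_t(D^n)$ whenever $D\cdot\beta=0$. In particular, the function $t\mapsto F_t((\omega+tK)^n)$ is continuous on $(0,t_0)$.
\end{theo}

\Proof We may assume that $D$ is integral. By Proposition \ref{slope}, $|\chi(D)|<e^{-t_1}$ whenever $t_\chi>s$. Moving $t$ towards $t_1$, we may assume that these norms are at most $\rho=e^{-t}$, and that $t<t_0$. Put
\[ y'=e'_s\bullet(1-e'_t)\bullet(1-L_D)^{\bullet n}. \]
By Proposition \ref{bounds}, $|\Phi(y')|_\rho\le C\rho^{np}$. By Theorem \ref{limit} and its proof, $y'$ has the limit $c\cdot\pt$, where $c=F_s(D^n)-F_t(D^n)$.

Suppose that $c\ne0$, and put $w=c^{-1}p^{-n}\Phi(y')g^{-1}1$. Then $|w|_\rho$ is bounded by a constant, and $w$ lies in the kernel of $\Phi(e'_t)$. Up to order $R$ we have
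\[ w\equiv a\cdot S^{-1}\pt, \]
where $a$ is the truncation at order $R$ of the $H^0$-component of $M_\tau(z_0)1$. By Corollary \ref{threshold}(i), $|a-1|_\rho<1$, since $t<t_0$.

Let $\sigma=\sigma_{D_0}$. The vector $S^{-1}\pt$ is fixed by $\sigma$ up to order $R$, because $e^{-D_0}\pt=\pt$. Hence
\[ b=a\,\sigma(w)-\sigma(a)\,w=a\,\sigma(a)\,\delta_{D_0}(w/a) \]
contains only monomials of order $>R$. Its norm $|b|_\rho$ is bounded by a constant.

Choose $\theta\in(0,1)$ with $\theta t>t_1$, and put $\rho'=\rho^\theta$. The norm at $\rho'$ of a monomial $b_\gamma Q^\gamma$ equals $|b_\gamma Q^\gamma|_\rho^\theta\,e^{-(1-\theta)\omega\cdot\gamma}$. So $|b|_{\rho'}\to0$ as $R\to\infty$. We also have $|a|_{\rho'}=1$, and $|w|_{\rho'}\ge1$ from the constant term of $w$. This contradicts Proposition \ref{bounds}(ii), applied at time $\theta t$ to the vector $w/a$.

The last assertion follows because the jump is a polynomial in $D$ divisible by $D\cdot\beta$, and $(\omega+t_1K)\cdot\beta=0$. \qed

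\section{Uniruled manifolds and contracted divisors}

\begin{theo}\label{vanish}
If $t>t_0$, then $F_t=0$.
\end{theo}

\Proof Otherwise some element of weight $n$ in $e_t$ has the limit $c\cdot\pt$ with $c\ne0$. By Proposition \ref{growth}, $c_1\cdot\beta\le C'+\omega\cdot\beta/t$ whenever $G_\beta\ne0$. This contradicts Corollary \ref{threshold}(ii). \qed

\begin{coro}\label{count}
Let $X$ be uniruled, and let $e$ be the idempotent of the points with $t_\chi\le t_0$. Then $\int_XD_1\cup\cdots\cup D_n$ is the limit of $\int_Xe*D_1*\cdots*D_n$. Consequently, for every $k$, the number of eigenvalues of $c_1*$ of order at most $t_0$, counted with multiplicity, is at least the rank of the intersection pairing
\[ {\rm Sym}^kH^1\times{\rm Sym}^{n-k}H^1\to\QQ . \]
In particular, it is at least $b_2(X)$.
\end{coro}

\Proof Here $t_0<\infty$, and $e=1-e_t$ for $t$ slightly larger than $t_0$. So the first assertion follows from Theorem \ref{vanish}. The pairing is thus the limit of a pairing which factors through $e*QH$, and the rank cannot increase in the limit. For $k=1$ the rank is $b_2(X)$ by the hard Lefschetz theorem. \qed

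\begin{theo}\label{orth}
Let $t$ not be a wall. There is a constant $C$ such that
\[ F_t(\Theta_\beta,D_1,\dots,D_{n-1})=0\quad\mbox{for all }D_i\in H^1 \]
whenever $(\omega+tK)\cdot\beta<-C$.
\end{theo}

\Proof We may assume that $F_t\ne0$. Choose a product $s$ of $e_t$ and $n$ elements $\hat D$ whose limit is not zero. It suffices to treat finitely many choices of integral classes $D_i$.

Put $y=e_t*\hat D_1*\cdots*\hat D_{n-1}$ and $c=\int y/\int s$. By (\ref{size}), $|c|\le\rho^{-1}$. So $y-cs$ has weight $n-1$ in $e_t$, and it has no component in $H^n$. By Lemma \ref{lead}, it has a limit $\ell\in H^{n-1}$.

For integral $D$ we have $|s*\hat D|<\rho$, by (\ref{size}) applied at a slightly later time. Hence $y*\hat D$ and $(y-cs)*\hat D$ have the same limit. This means that
\[ F_t(D,D_1,\dots,D_{n-1})=\int_X\ell\cup D . \]
Now apply Proposition \ref{growth} to $y-cs$. The $H^n$-component of the coefficient of $Q^\beta$ in $\ell\cup M_0(z)1$ is $\ell\cup\Theta_\beta\,z^{-c_1\cdot\beta-1}$. It must vanish if $c_1\cdot\beta+1>C'+\omega\cdot\beta/t$. \qed

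\section{Minimal models}

Let $\pi:X\to Y$ be a birational morphism to a normal projective variety whose canonical divisor is $\QQ$-Cartier and nef. Suppose that
\[ K=P+\sum a_iE_i,\qquad P=\pi^*K_Y,\quad a_i>0, \]
where the $E_i$ are exceptional divisors. Then $t_0=\infty$. Let $\nu$ be an ample class whose values on a basis of $N_1(X)$, together with $1$, are linearly independent over $\QQ$.

\begin{opr}
{\rm We call $\pi$ {\em visible} if, for some $\varepsilon>0$ and all $m$, each $E_i$ lies in the span of the classes $\Theta_\beta$ with $\pi_*\beta=0$ and $c_1\cdot\beta\ge\max(m,\varepsilon\,\nu\cdot\beta)$.}
\end{opr}

\begin{theo}\label{minimal}
Let $\pi$ be visible, and let $\omega=MP+\nu$ for a sufficiently large integer $M$. Then $F_t(K^n)=K_Y^n$ for all $t$ beyond the last wall.
\end{theo}

\Proof By Theorem \ref{orth}, every $E_i$ lies in the kernel of $F_t$ for $t>1/\varepsilon$. This bound does not depend on $M$.

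The values of $P$ on effective classes are non-negative and discrete. So the leading monomials of the coefficients of the characteristic polynomial of $c_1*$ do not depend on $M$, once $M$ is large. By the Newton polygon, the classes $\beta$ of the walls then belong to a finite set independent of $M$. The time of such a wall is $MP\cdot\beta+\nu\cdot\beta>0$. For large $M$ it follows that either $P\cdot\beta=0$, or $P\cdot\beta>0$ and the time exceeds $1/\varepsilon$.

In the first case $F_t(P^n)$ does not jump, by Theorem \ref{wall}. In the second case $K\cdot\beta=-1$ forces $E_i\cdot\beta\ne0$ for some $i$. Choose $a\in\QQ$ with $(P+aE_i)\cdot\beta=0$. On both sides of the wall, $F_t(P^n)=F_t((P+aE_i)^n)$, and the right-hand side does not jump.

Thus $F_t(P^n)=P^n=K_Y^n$ for all $t$. For large $t$ the $E_i$ lie in the kernel, so $F_t(K^n)=F_t(P^n)$. \qed

\begin{exam}
{\rm Suppose that the exceptional locus of $\pi$ is a smooth divisor $E$, and that $-K$ is $\pi$-ample. Then $\pi$ is visible.

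Indeed, $-E$ is $\pi$-ample, and the general fibre of $E\to\pi(E)$ is a Fano manifold. For contracted classes $\beta$, the invariants of $X$ are those of $E$ twisted by the inverse Euler class of its normal bundle. Put $a=-E\cdot\beta$. By Coates--Givental \cite{CG}, multiplying the coefficient of $Q^\beta$ in the $J$-function of $E$ by $\prod_{k=0}^{a-1}(\lambda+E-kz)$ gives a point of the twisted cone. Since $c_1\cdot\beta>0$, this point is $1+O(z^{-2})$, so it is the twisted $J$-function. Dividing by $\lambda+E$ and putting $\lambda=0$, we get
\[ \Theta_\beta=(-1)^{a-1}(a-1)!\sum_\gamma G^E_\gamma\cdot E, \]
where $\gamma$ runs over the classes on $E$ with image $\beta$.

Now choose a class of least $\nu$-degree among the contracted free classes on $E$ whose $c_1(E)$-degree is at least $m$, and let $\beta$ be its image. By Lemma \ref{free}(ii), applied to $E$, the sum is positive. As $m\to\infty$ we have $c_1\cdot\beta\to\infty$. Finally, $c_1\cdot\beta\ge\varepsilon\,\nu\cdot\beta$ on all contracted classes, because $-K$ is $\pi$-ample.}
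\end{exam}

We do not know whether every resolution of a minimal model with terminal singularities is visible.

\end{document}
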